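# On Conway mutation and the bigrading of knot Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how Conway mutation changes bigraded knot Floer homology. The difference between the Poincaré polynomials of two mutant knots is given by an explicit formula in the immersed curve invariants of the two tangles. It is always a multiple of the corresponding difference for the Conway and Kinoshita–Terasaka knots. Moreover, the four knots obtained from a single Conway sphere satisfy a linear relation. For knots, all gradings are absolute. As an application, we bound the genus of a mutant in terms of the genus of the original knot.

## Introduction

Suppose a 2-sphere meets an oriented knot $K\subset S^3$ transversely in four points. Rotating one of the two resulting tangles by $\pi$ about one of three axes produces a Conway mutant of $K$. These rotations and the identity form a Klein four-group $G=\{1,x,y,z\}$, where $z$ denotes the rotation that exchanges the two inward pointing tangle ends. After applying $x$ or $y$, we reverse the orientation of all components of the rotated tangle. We write $K^\mu$ for the result of applying $\mu\in G$, and use the same notation for links and tangles.

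We work over $\mathbb F_2$. For an oriented link $L\subset S^3$, let $A$ be the total Alexander grading on $\widehat{HFL}(L)$, $M$ the Maslov grading and $\delta=A-M$. Let
$$P_L=\sum_{k,a}\dim\widehat{HFL}(L;\,\delta=k,\,A=a)\,\delta^kt^a\ \in\ \Lambda:=\mathbb Z[\delta^{\pm1},t^{\pm1}].$$
For knots, this is the Poincaré polynomial of $\widehat{HFK}$. A bar denotes the substitution $t\mapsto t^{-1}$, and a star inverts both $\delta$ and $t$. Recall that $\overline{P_L}=P_L$ [OS08]. We abbreviate $V=t^{1/2}+t^{-1/2}$.

**Mutation.** The polynomial $P_K$ is not a mutation invariant [OS04a]. For suitable chiralities, the Conway and Kinoshita–Terasaka knots have [BG12]
$$P_C=1+(1+\delta)(t^3+3t^2+3t+2+3t^{-1}+3t^{-2}+t^{-3}),$$
$$P_{KT}=1+(1+\delta)(t^2+4t+6+4t^{-1}+t^{-2}),$$
so that
$$\Theta:=P_C-P_{KT}=(1+\delta)(t+2+t^{-1})(t-t^{-1})^2.$$
Baldwin and Levine conjectured that $P_L(\delta,1)$ is invariant [BL12]. In his thesis [Zib16], Zibrowius treated mutation about the $(2,-3)$-pretzel tangle, for which he also proved bigraded invariance for one orientation. Later, he showed that $P_L(\delta,1)$ is invariant under every Conway mutation, up to a power of $\delta$ [Zib19]. To our knowledge, this is the strongest general result so far. Our main theorem says that the example above generates all others.

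**Theorem 0.1.** *For every knot $K\subset S^3$ and every Conway mutant $K^\mu$,*
$$P_K-P_{K^\mu}\in\Theta\cdot\Lambda .$$
*Hence the differences between the Poincaré polynomials of mutant knots generate exactly the ideal $(\Theta)$.*

Setting $t=1$ gives the invariance of $\delta$-graded $\widehat{HFK}$, now with its absolute grading. The factor $(1+t)^4$ of $\Theta$ gives further invariants. For example, in each $\delta$-grading, mutation preserves the dimension of the part in even Alexander gradings, and also the sum $\sum_a(-1)^aa^2\dim\widehat{HFK}(K;\delta,a)$.

**Theorem 0.2.** *As absolutely bigraded vector spaces,*
$$\widehat{HFK}(K)\oplus\widehat{HFK}(K^z)\cong\widehat{HFK}(K^x)\oplus\widehat{HFK}(K^y).$$

**A formula for the difference.** Zibrowius' invariant $\operatorname{HFT}(T)$ of a 4-ended tangle $T$ is a collection of rational curves and special curves $\mathbf s_n(c_u)$, $\mathbf s_n(c'_u)$ on the 4-punctured sphere. Here $n\geq1$ and $u\in\mathbb QP^1$ is a slope. Every slope has a parity $\mu_u\in\{x,y,z\}$. For $\mu_u\neq z$, let $f$ be the graded multiplicity of $\mathbf s_n(c_u)$ in $\operatorname{HFT}(T)$, normalised as in section 3, and set $D_{u,n}(T)=f-\bar f$.

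**Theorem 0.3.** *Let the knot $K$ be the union of a tangle $T_2$ and the reversed mirror image of a tangle $T_1$. There is an integer $k$ such that for $\mu\in\{x,y,z\}$,*
$$P_K-P_{K^\mu}=\delta^k(1+\delta)\,V\sum_u\sum_{m,n\geq1}\min(m,n)\,D_{u,m}(T_1)^*\,D_{u,n}(T_2).$$
*For $\mu=x,y$, the sum is over the slopes of parity $\mu$. For $\mu=z$, it is over the slopes of parity $x$ or $y$. In particular, mutation preserves bigraded $\widehat{HFK}$ unless both tangles have special components of a common slope of parity $x$ or $y$.*

Since $\widehat{HFK}$ detects the Seifert genus $g$ [OS04b], we obtain some purely topological statements.

**Corollary 0.4.** *Let $K$ be a non-trivial knot.*

1. $\max\{g(K),g(K^z)\}=\max\{g(K^x),g(K^y)\}$.
2. *If $K$ and $K^\mu$ both have genus at most 2, their bigraded knot Floer homologies agree.*
3. $g(K^\mu)\leq 3g(K)-2$.

For links, we prove a weaker statement, in which the $\delta$-grading is only relative.

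**Theorem 0.5.** *Let $L\subset S^3$ be an oriented link. After multiplying each $P_{L^\mu}$ by a suitable power of $\delta$, we have $P_L+P_{L^z}=P_{L^x}+P_{L^y}$, and $P_L-P_{L^\mu}$ is divisible by $(1+\delta)(1-t)^2$.*

**Related work.** Our proofs rest on Zibrowius' glueing theorem [Zib20] and his structure theorems for $\operatorname{HFT}$ [Zib19], which we quote in section 1. He proved a bigraded conjugation symmetry for components of slope 0 and expected it to extend to all slopes. We prove the single-variable form of this extension in proposition 3.1.

Bigraded invariance was previously known for certain oriented pretzel tangles [Zib16, Zib20] and, by work of Lambert-Cole, for sufficiently twisted positive mutants [LC18]. The calculations in section 2 are close to those of Kotelskiy, Watson and Zibrowius for the $\delta$-grading [KWZ21] and those of Lidman, Moore and Zibrowius for the Alexander grading [LMZ20]. In section 5, we split skein triangles by a dimension count, in the spirit of [MO07], and we use a bound on $\delta$-gradings which also appears in [DL11]. For the parallel story in Khovanov homology, see [KWZ26].

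**Outline.** Section 1 reviews $\operatorname{HFT}$, and section 2 computes pairings of its components. Section 3 extends conjugation symmetry to all slopes. In section 4, we derive the mutation formula for links. Section 5 fixes the absolute $\delta$-grading for knots, and section 6 completes the proofs.

## 1. The curve invariant of a 4-ended tangle

Let $T$ be an oriented 4-ended tangle in $B^3$ and $S=\partial B^3\smallsetminus\partial T$. We view $S$ as the quotient of $\mathbb R^2\smallsetminus\mathbb Z^2$ by the group generated by the half-turns about lattice points. Translations by $\mathbb Z^2$ induce the action of $G$ on $S$.

**Definition 1.1.** Let $u=p/q$ be a slope in lowest terms. Its **parity** $\mu_u\in\{x,y,z\}$ is induced by the translation by $(q,p)$. The lines of slope $u$ through lattice points project to two arcs $c_u$ and $c'_u$. The element $\mu_u$ preserves each arc, and the other two non-trivial elements of $G$ exchange them.

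We call $u$ **mixed** if $\mu_u\neq z$, that is, if each arc joins an inward to an outward pointing end. The **connectivity** of $T$ is the element of $\{x,y\}$ that exchanges the two ends of each open strand. For $w=p'/q'$, we write $|u\cdot w|=|pq'-p'q|$.

**Definition 1.2.** Let $c\in\{c_u,c'_u\}$. A thin neighbourhood of $c$ is covered by a strip around the real axis, punctured at the integers. The deck group is generated by the half-turns about the integers. A graph of a function in this strip is determined up to homotopy by the sequence $\sigma\colon\mathbb Z\to\{\pm1\}$ of its signs at the punctures.

- A constant sequence projects to the **rational curve** $\mathbf r(u)$, which does not depend on the choice of $c$. We write $\mathbf r_X(u)$ for this curve with an indecomposable local system $X$.
- A sequence of alternating blocks of length $2n$ projects to the **special curve** $\mathbf s_n(c)$.

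These are the **linear curves** of slope $u$.

A half-turn acts on the sequence of $\mathbf s_n(c)$ as an odd translation. So all $4n$ translates of this sequence are lifts of $\mathbf s_n(c)$. It follows that $\mu_u$ preserves every linear curve of slope $u$. The other two non-trivial elements of $G$ exchange $\mathbf s_n(c_u)$ with $\mathbf s_n(c'_u)$. They reverse the direction of $\mathbf r(u)$, so they also exchange $\mathbf r_X(u)$ with $\mathbf r_{X^{-1}}(u)$.

**Gradings.** We use the following geometric form of the bigrading from [Zib20], with the Alexander grading divided by 2. The horizontal line field on $\mathbb R^2$ descends to $S$. A $\delta$-grading on a curve is a real lift $\theta$ of the angle between its tangent line and this line field. An Alexander grading is a lift of the curve to the infinite cyclic cover $\tilde S$ defined by sending the meridians of the inward and outward pointing ends to $+1$ and $-1$, respectively.

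An intersection point of two bigraded curves $\gamma,\gamma'$ has $\delta$-grading $\lceil(\theta'-\theta)/\pi\rceil$. Its Alexander grading is the deck translation between the two lifts. We write $\langle\gamma,\gamma'\rangle$ for the Poincaré polynomial of the Lagrangian Floer homology $HF(\gamma,\gamma')$.

We allow formal shifts by $t^{1/2}$ and regard collections of bigraded curves as linear combinations over $R=\mathbb Z[\delta^{\pm1},t^{\pm1/2}]$. Then $\langle f\gamma,f'\gamma'\rangle=f^*f'\langle\gamma,\gamma'\rangle$. Exchanging the two arguments inverts both gradings, up to a fixed shift in $\delta$.

The action of $G$ lifts to $\tilde S$. Indeed, $z$ has a fixed point, so it lifts to an involution. Lifts of $x$ and $y$ invert the deck group, so all of them are involutions. Hence any lift of $x$ commutes with the lift of $z$. We fix one such lift. As $G$ preserves the line field, it now acts on bigraded curves. The element $z$ is $R$-linear and preserves the pairing, whereas for $\nu\in\{x,y\}$,
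$$\nu(f\gamma)=\bar f\,\nu\gamma\qquad\text{and}\qquad\langle\nu\gamma,\nu\gamma'\rangle=\overline{\langle\gamma,\gamma'\rangle}.\tag{1}$$

**Theorem 1.3** (Zibrowius). *The invariant $\operatorname{HFT}(T)$ is a collection of bigraded curves with local systems on $S$, well-defined up to an overall grading shift. It has the following properties.*

**(a) Glueing** [Zib20, theorem 5.9]. *Let $L=L(T_1,T_2)$ be the union of $T_2$ and the reversed mirror image of $T_1$. Up to a monomial,*
$$\langle\operatorname{HFT}(T_1),\operatorname{HFT}(T_2)\rangle=V^iP_L,$$
*where $i=0$ if $T_1$ and $T_2$ have the same connectivity and $i=1$ otherwise.*

**(b) Naturality** [Zib19, theorem 0.2], [Zib20]. *The bigraded invariant commutes with the action of the mapping class group of $S$. Reversing all orientations of $T$ inverts the Alexander grading. In particular, $\operatorname{HFT}(T^\mu)=\mu\operatorname{HFT}(T)$.*

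**(c) Components** [Zib19, theorem 0.5], [KWZ21, lemma 3.11]. *Every component is linear, and special components carry trivial local systems. The parity of each rational component is the connectivity of $T$. The rational tangle $Q_u$ of slope $u$ has invariant $\mathbf r(u)$.*

**(d) Conjugation symmetry in slope 0** [Zib19, theorem 0.9]. *Grade the curves of slope 0 such that their intersection points with $c_\infty\cup c'_\infty$ have $\delta$-grading 0 and mean Alexander grading 0. Let $f[\gamma]$ be the graded multiplicity of $\gamma$ in $\operatorname{HFT}(T)$. After an overall shift of the Alexander grading,*
$$\overline{f[\mathbf r_X(0)]}=f[\mathbf r_{X^{-1}}(0)]\qquad\text{and}\qquad\overline{f[\mathbf s_n(c_0)]}=f[\mathbf s_n(c'_0)].$$
*If $\mu_0$ is the connectivity of $T$, the second identity is the specialisation of the multivariate identity*
$$\overline{f[\mathbf s_n(c_0)]}\,\big(t_1^{1/2}+t_1^{-1/2}\big)=f[\mathbf s_n(c'_0)]\,\big(t_2^{1/2}+t_2^{-1/2}\big),$$
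*where $t_1$ and $t_2$ are the colours of the strands with ends $\partial c_0$ and $\partial c_0'$, and the bar inverts all colours.*

For $\Gamma=\operatorname{HFT}(T)$, let $\Gamma_u$ be the sum of the components of slope $u$.

**Lemma 1.4.** *Let $u$ be any slope.*

1. *There is an integer $a_u$ such that $\nu\Gamma_u=t^{a_u}\Gamma_u$ for all $\nu\in\{x,y\}\smallsetminus\{\mu_u\}$.*
2. *If $\mu_u=z$, then $z\Gamma_u=\Gamma_u$.*
3. *If $\mu_u$ is the connectivity of $T$, the multiplicities of all special curves of slope $u$ are divisible by $V$.*

*Proof.* By (b), we may apply an affine mapping class and assume $u=0$.

If $\mu_0=z$, then $z$ sends each bigraded component $\gamma$ of slope 0 to $t^k\gamma$ for some $k$. As $z$ is a linear involution, $k=0$. This proves 2.

The element $\nu$ preserves $c_\infty\cup c'_\infty$, and every curve of slope 0 meets these two arcs equally often. So $\nu$ changes the mean Alexander grading in (d) by a reflection which does not depend on the curve. Thus 1 restates (d). If $\mu_0=z$, the shifts for $x$ and $y$ agree by 2.

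Part 3 follows from the multivariate identity, because $1+t_1$ and $1+t_2$ are coprime. ∎

## 2. Pairing linear curves

Let $u$ be mixed. We give all linear curves of slope $u$ the same $\delta$-grading, meaning that their angle lifts are close to one another. By (1), each of them has a unique shift by a power of $t^{1/2}$ which is fixed by $\mu_u$. We call these curves **centred**, and from now on the symbols $\mathbf r_X(u)$ and $\mathbf s_n(c)$ refer to them. The element $z$ permutes the centred curves, and $\mathbf r(u)$ is fixed by all of $G$.

In the strip of definition 1.2, a lift of a curve runs once along $c$ between any two consecutive punctures. We call this a **passage** and label it by the half-integer in the middle. The curve $\mathbf r(u)$ has 2 passages, and $\mathbf s_n(c)$ has $4n$.

Index the lifts of $c$ to $\tilde S$ such that $\mu_u$ acts by $h\mapsto-h$. Then each passage has an Alexander grading $h$. Going past a puncture of the strip is a full turn around a puncture of $S$. Since $u$ is mixed,
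$$h(k+\tfrac12)-h(k-\tfrac12)=\pm(-1)^k\sigma(k),$$
with a fixed overall sign. For centred curves, this has the following consequences.

- On $\mathbf r(u)$, the values of $h$ are $\pm\frac12$.
- On $\mathbf s_n(c)$, we have $h=0$ at all passages at even distance from the sign changes of $\sigma$. At the other passages, $h=\eta$ on the positive blocks and $h=-\eta$ on the negative blocks, for some $\eta=\pm1$.

So the graded number of passages is $V$ for $\mathbf r(u)$ and $n(t+2+t^{-1})=nV^2$ for $\mathbf s_n(c)$.

**Lemma 2.1.** *Let $\gamma$ be a bigraded linear curve of slope $w\neq u$ and $c\in\{c_u,c'_u\}$. If $u$ is mixed, then $\langle\gamma,\mathbf r(u)\rangle$ is $V$ times a non-zero polynomial with non-negative coefficients, and*
$$\langle\gamma,\mathbf r_X(u)\rangle=\dim X\cdot\langle\gamma,\mathbf r(u)\rangle,\qquad\langle\gamma,\mathbf s_n(c)\rangle=nV\langle\gamma,\mathbf r(u)\rangle.$$
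*For arbitrary slopes $w\neq u$,*
$$\dim HF(\mathbf r(w),\mathbf r_X(u))=2\dim X\,|u\cdot w|,\qquad\dim HF(\mathbf r(w),\mathbf s_n(c))=4n\,|u\cdot w|.$$

*Proof.* Draw all curves with tangent lines close to their slopes. Then any two lifts to the plane with slopes $u$ and $w$ meet exactly once. So there are no bigons, and all intersection points have the same $\delta$-grading.

Draw the curve of slope $u$ in a neighbourhood of $c$ so thin that $\gamma$ meets it only in segments crossing $c$ once. Each such segment meets each passage once. So the pairing is the graded count of $\gamma\cap c$, times the graded number of passages, times the dimensions of the local systems. The curve $\mathbf r(u)$ can be drawn near either arc, which gives the graded identities. The dimensions follow since $\mathbf r(w)$ meets $c$ in $|u\cdot w|$ points. ∎

**Lemma 2.2.** *For any slope $u$, the curves $\mathbf r_X(u)$, $\mathbf s_m(c_u)$ and $\mathbf s_n(c'_u)$ pair trivially with one another. If $u$ is mixed, then $\langle\mathbf r_X(u),\mathbf r_Y(u)\rangle\in(1+\delta)\mathbb Z$, and for $c\in\{c_u,c'_u\}$,*
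$$\langle\mathbf s_m(c),\mathbf s_n(c)\rangle=\min(m,n)\,(1+\delta)\,V^2.$$

*Proof.* The first three curves can be drawn disjointly. Two parallel rational curves can be drawn with two intersection points, in Alexander grading 0 and $\delta$-gradings 0 and 1. The differential is then a square matrix, whose kernel and cokernel have the same dimension.

For the last formula, we may assume $m\leq n$. Consider lifts of the two curves to the strip, drawn as graphs, with sequences $\sigma$ and $\sigma'$. Two consecutive crossings of these graphs bound a bigon if and only if $\sigma=\sigma'$ at all integers between them. So if $\sigma\neq\sigma'$, this pair of lifts contributes one homology generator for each interval $I=(a,b)$ with integer ends such that

- $\sigma=\sigma'$ at all integers in $I$, and
- $\sigma-\sigma'$ is non-zero at $a$ and $b$, with opposite signs.

The $\delta$-grading of this generator is 0 or 1, depending on the sign of $\sigma-\sigma'$ at $a$. Its Alexander grading is $h'-h$ at any passage in $I$. We need to count these generators modulo the deck group. So we fix $\sigma$, work modulo translation by $4m$, and let $\sigma'$ run through all its translates.

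Both sequences change sign an odd number of times in $I$. Except at the two outermost passages of $I$, they change sign simultaneously and in the same direction. This happens at most once, since otherwise the block lengths would agree and $\sigma=\sigma'$. There remain two cases.

(i) Each sequence changes sign exactly once in $I$, and they do so in opposite directions. The offset $\ell$ from the sign change of $\sigma$ to that of $\sigma'$ can be any integer with $|\ell|<2m$.

(ii) There is one simultaneous sign change, and $\sigma$ also changes sign at both ends of $I$. This occurs if and only if $m<n$, and then exactly once for each sign change of $\sigma$.

Fix one of the two sign changes in a period of $\sigma$. The $4m-1$ generators of type (i) have the same $\delta$-grading. Evaluate $h'-h$ at the sign change of $\sigma'$, where $h'=0$. We obtain 0 for the $2m-1$ even offsets, and each of $\pm1$ for $m$ odd offsets. The generator of type (ii) has Alexander grading 0 and the other $\delta$-grading. For the second sign change of $\sigma$, the two $\delta$-gradings swap roles.

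If $m=n$, the two generators of type (ii) are absent. Instead, the parallel lifts $\sigma=\sigma'$ contribute $1+\delta$. In either case, the total is
$$(1+\delta)\big((2m-1)+m(t+t^{-1})+1\big)=m(1+\delta)V^2.\qquad∎$$

## 3. Symmetry relations for all slopes

Lemma 1.4 provides a centre of symmetry for each slope separately. We now show that these centres coincide.

By lemma 2.1, there are numbers $W_u\geq0$, positive precisely when $\Gamma_u\neq0$, such that
$$\dim HF(\mathbf r(w),\Gamma_u)=W_u\,|u\cdot w|\qquad\text{for all }w\neq u.\tag{2}$$

**Proposition 3.1.** *After a shift by a power of $t^{1/2}$, the invariant $\Gamma=\operatorname{HFT}(T)$ satisfies $\nu\Gamma_u=\Gamma_u$ for all slopes $u$ and all $\nu\in\{x,y\}\smallsetminus\{\mu_u\}$.*

*Proof.* Consider the integers $a_u$ from lemma 1.4 for the finitely many slopes that occur in $\Gamma$. It suffices to show that they all have the same value $a$, for then $t^{a/2}\Gamma$ has the required property. We may assume that at least two slopes occur.

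Let $w$ be a mixed slope that does not occur in $\Gamma$, and set $\varphi_u=\langle\mathbf r(w),\Gamma_u\rangle$. As $\mathbf r(w)$ is fixed by $G$, equation (1) gives $\bar\varphi_u=t^{a_u}\varphi_u$. So the mean Alexander grading of $\varphi_u$ is $-a_u/2$.

By the glueing theorem, $\sum_u\varphi_u$ is a monomial times the symmetric polynomial $V^iP_{L(Q_w,T)}$. Hence its mean Alexander grading lies in $\frac12\mathbb Z$. By (2), this means that
$$a(w):=\frac{\sum_uW_u\,|u\cdot w|\,a_u}{\sum_uW_u\,|u\cdot w|}\in\mathbb Z.$$
This expression defines a continuous function on $\mathbb RP^1$, which is integral on a dense subset. So it is a constant $a$, and
$$\sum_uW_u(a_u-a)\,|u\cdot w|=0\qquad\text{for all }w\in\mathbb R^2.$$
At a non-zero vector $w$ of slope $u$, all summands except the one for $u$ are smooth. Therefore $a_u=a$. ∎

We call this normalisation of $\Gamma$ **symmetric**, and use it from now on. If $\Gamma$ is symmetric, so is $\mu\Gamma$, since $G$ is abelian.

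**Corollary 3.2.** *If $\mu_u=z$, then $\Gamma_u$ is fixed by $G$. If $u$ is mixed and $\{\mu_u,\nu\}=\{x,y\}$, then*
$$\nu\Gamma_u=\Gamma_u\qquad\text{and}\qquad\mu_u\Gamma_u=z\Gamma_u.$$
*In particular, $\Gamma+z\Gamma=x\Gamma+y\Gamma$.*

*Proof.* Combine proposition 3.1 with $xy=z$. ∎

**Definition 3.3.** For mixed $u$, write $\Gamma_u=\sum_\gamma f_\gamma\gamma$ as a combination of centred curves. The **defect** of $T$ at $\gamma$ is $D_\gamma(T)=f_\gamma-\bar f_\gamma$. We write $D_{u,n}(T)$ for the defect at $\mathbf s_n(c_u)$.

A centred curve satisfies $\nu\gamma=z\gamma$. So $\nu\Gamma_u=\Gamma_u$ says that
$$f_{z\gamma}=\bar f_\gamma.\tag{3}$$

## 4. The mutation formula

Let $L=L(T_1,T_2)$ and $L^\mu=L(T_1,T_2^\mu)$. Set $\Gamma^j=\operatorname{HFT}(T_j)$ and
$$F^\mu=\langle\Gamma^1,\mu\Gamma^2\rangle.$$
For each mixed slope $u$, let $\mathcal O_u$ contain one curve from each $z$-orbit of centred curves of slope $u$ that has two elements. We choose it to contain the curves $\mathbf s_n(c_u)$. Define
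$$E_u=\sum_{\gamma',\gamma\in\mathcal O_u}D_{\gamma'}(T_1)^*\,D_\gamma(T_2)\,\langle\gamma',\gamma-z\gamma\rangle.$$

**Proposition 4.1.** *There are integers $k_\mu$ such that $F^\mu=\delta^{k_\mu}V^iP_{L^\mu}$. Moreover,*
$$F^1-F^x=\sum_{\mu_u=x}E_u,\qquad F^1-F^y=\sum_{\mu_u=y}E_u,\qquad F^1-F^z=\sum_{u\text{ mixed}}E_u.$$

*Proof.* We first claim that
$$\langle\Gamma^1_w,\mu\Gamma^2_u\rangle\text{ is independent of }\mu\text{ if }w\neq u.\tag{4}$$
By corollary 3.2, it suffices to consider mixed $u$ and $\mu=z$. By lemma 2.1, a centred curve $\gamma$ of slope $u$ and its image $z\gamma$ have the same pairing with any curve of slope $w$. This proves (4).

Next, given $w$, choose $\nu\in\{x,y\}\smallsetminus\{\mu_w\}$. Then for all $u$,
$$\overline{\langle\Gamma^1_w,\Gamma^2_u\rangle}=\langle\Gamma^1_w,\nu\Gamma^2_u\rangle=\langle\Gamma^1_w,\Gamma^2_u\rangle.$$
The first equality follows from (1) and proposition 3.1. The second follows from (4) if $u\neq w$, and from proposition 3.1 if $u=w$. So $\overline{F^1}=F^1$, and likewise $\overline{F^\mu}=F^\mu$. By theorem 1.3(a) and (b), $F^\mu$ is a monomial times $V^iP_{L^\mu}$. Both polynomials are symmetric, so this monomial is a power of $\delta$.

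By (4) and corollary 3.2, it remains to show that $\langle\Gamma^1_u,\Gamma^2_u-z\Gamma^2_u\rangle=E_u$ for mixed $u$. Equation (3) gives
$$\Gamma^2_u-z\Gamma^2_u=\sum_{\gamma\in\mathcal O_u}D_\gamma(T_2)\,(\gamma-z\gamma).$$
Since $z$ preserves the pairing, we have $\langle z\gamma',\gamma-z\gamma\rangle=-\langle\gamma',\gamma-z\gamma\rangle$. So the components of $\Gamma^1_u$ that are fixed by $z$ do not contribute. By (3), each other orbit $\{\gamma',z\gamma'\}$ contributes with the coefficient $D_{\gamma'}(T_1)^*$. ∎

*Proof of theorem 0.5.* Proposition 4.1 gives $F^1+F^z=F^x+F^y$. Every defect is divisible by $t^{1/2}-t^{-1/2}$. By lemma 2.2, every pairing in $E_u$ is divisible by $1+\delta$. Hence $F^1-F^\mu$ is divisible by $(1+\delta)(1-t)^2$, which is coprime to $V$. So the polynomials $\delta^{k_\mu}P_{L^\mu}$ have the required properties. ∎

**Example 4.2.** The invariant of the $(2,-3)$-pretzel tangle consists of $\mathbf r(\frac12)$, $\mathbf s_1(c_0)$ and $\mathbf s_1(c'_0)$ [Zib16]. If both strands point upwards, then $\mu_0=z$, so all defects vanish. This is the bigraded invariance found in [Zib16]. If one strand is reversed, the slope 0 becomes mixed, and $D_{0,1}=\pm(t-t^{-1})$ up to a power of $\delta$.

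## 5. The absolute $\delta$-grading

Fix a link diagram in which the mutating tangle occupies a disc, and fix one of the three rotations of this disc. For an oriented link $L$ with such a diagram, let $L'$ be the mutant. The crossings of the two diagrams correspond to one another and have the same signs. By theorem 0.5, there is an integer $d(L)$ such that
$$P_{L'}(\delta,1)=\delta^{d(L)}P_L(\delta,1).$$

**Theorem 5.1.** *For every knot $K$, we have $d(K)=0$.*

We prove this for positive diagrams first, and then make any diagram positive without changing $d$.

**Lemma 5.2.** *If all crossings in the diagram of a knot $K$ are positive, then $d(K)=0$.*

*Proof.* Suppose the diagram has $k$ crossings and $s$ Seifert circles, and set $g=(k-s+1)/2$. By [OS03], $\widehat{HFK}(K)$ is the homology of a complex generated by Kauffman states. At a positive crossing, a marker between the two outgoing strands contributes $(A,\delta)=(\frac12,\frac12)$. A marker in the opposite quadrant contributes $(-\frac12,\frac12)$, and one in either side quadrant contributes $(0,0)$.

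So a state with $j$ markers of the first two kinds has $A\leq\delta=j/2$. The state determines a smoothing of the diagram into a single circle, which differs from the Seifert smoothing at exactly $k-j$ crossings. Hence $k-j\geq s-1$, that is, $\delta\leq g$.

The Alexander polynomial $\Delta_K$ of a positive diagram has degree $g$ [Cro89]. So $\widehat{HFK}(K)$ is non-zero in Alexander grading $g$, where necessarily $\delta=g$. Thus the maximal $\delta$-grading of $\widehat{HFK}(K)$ is $\deg\Delta_K$. The same holds for $K'$, whose diagram is also positive, and $\Delta_{K'}=\Delta_K$. ∎

We need the graded form of Manolescu's unoriented skein triangle.

**Fact 5.3** [MO07, section 3]. *Let $L_+$ have a connected diagram with a distinguished positive crossing. Let $L_v$ be the oriented resolution and $L_h$ the other resolution, oriented arbitrarily. Let $l$ be the maximal number of components of the three links. Then the groups $\widehat{HFL}(L_\bullet)\otimes(\mathbb F_2^2)^{\otimes(l-|L_\bullet|)}$, with the extra factors in $\delta$-grading 0, form an exact triangle. Its maps are homogeneous with respect to $\delta$. Their degrees depend only on the numbers of components and of negative crossings of the three diagrams.*

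Now take a small disc, inside or outside the mutating disc, that meets the diagram of a knot $K$ in a cap and a cup. Let $K_n$ be obtained by replacing these two arcs with the positive 2-braid with $n$ crossings. Since $K$ is a knot, each of the two strands outside the small disc joins a top end to a bottom end. So we can orient $K_n$ such that both strands of the braid point upwards.

**Lemma 5.4.** *For all sufficiently large $n$, we have $d(K_n)=d(K)$.*

*Proof.* Let $T$ be the tangle outside the small disc. Then $K=L(Q_u,T)$ and $K_n=L(Q_{w_n},T)$, where $w_n=w_0+nu$ as primitive vectors.

For a link $L$ with at most two components, set $p_L(\delta)=2^{2-|L|}P_L(\delta,1)$ and $N(L)=p_L(1)$. By the glueing theorem, $N(K)$ and $N(K_n)$ are the dimensions of the pairings of $\operatorname{HFT}(T)$ with $\mathbf r(u)$ and $\mathbf r(w_n)$.

As $K$ is a knot, $\mu_u$ is not the connectivity of $T$. So $\operatorname{HFT}(T)$ has no rational component of slope $u$, and its special components of slope $u$ pair trivially with $\mathbf r(u)$. For large $n$, equation (2) therefore gives
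$$N(K)=\sum_sW_s\,|s\cdot u|,\qquad N(K_n)=\sum_sW_s\,|s\cdot w_n|.$$
Also, $|s\cdot w_{n+1}|=|s\cdot w_n|+|s\cdot u|$ for large $n$ and each of the finitely many slopes $s$ that occur. Hence
$$N(K_{n+1})=N(K_n)+N(K).$$

Apply fact 5.3 to $(L_+,L_v,L_h)=(K_{n+1},K_n,K)$. By the dimension count, the triangle is a short exact sequence, so
$$p_{K_{n+1}}=\delta^{\alpha_n}p_{K_n}+\delta^{\beta_n}p_K$$
for some $\alpha_n$ and $\beta_n$. The three mutant diagrams also form a skein triple, with the same values of $N$ and the same numbers of components and negative crossings. So the mutants satisfy this identity with the same exponents. Differentiating both identities at $\delta=1$ and subtracting, we find
$$d(K_{n+1})N(K_{n+1})=d(K_n)N(K_n)+d(K)N(K).$$
Thus $(d(K_n)-d(K))\,N(K_n)$ is independent of $n$ for large $n$. The first factor is an integer and the second tends to infinity. So the first factor vanishes. ∎

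*Proof of theorem 5.1.* We induct on the number of negative crossings, starting from lemma 5.2.

Near a negative crossing, push two fingers out of the over-strand, both to the same side of it. One starts just before the crossing and the other just after. Move the first finger underneath the under-strand until the two fingertips face each other. This is a new diagram of $K$, and the fingertips form a cap and a cup.

Let $n$ be large and odd. Then $K_n$ is a knot, and $d(K_n)=d(K)$ by lemma 5.4. Orient $K_n$ like $K$ away from the chosen crossing. The short piece of the over-strand between the two fingers now has the opposite orientation, so the chosen crossing has become positive. Both sides of the first finger run in the original direction of the over-strand, but pass underneath the under-strand. So these two crossings are positive, as are the $n$ crossings of the braid. Hence $K_n$ has one negative crossing fewer than the original diagram of $K$. ∎

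## 6. Mutation of knots

Let $K=L(T_1,T_2)$ be a knot. Then $i=1$, and the two tangles have different connectivities.

*Proof of theorems 0.2 and 0.3.* Every $E_u$ vanishes at $t=1$, so $F^\mu(\delta,1)$ does not depend on $\mu$. By theorem 5.1, neither does $P_{K^\mu}(\delta,1)$. Hence the integers $k_\mu$ in proposition 4.1 all agree. Theorem 0.2 now follows from $F^1+F^z=F^x+F^y$.

By theorem 1.3(c), the two tangles have no rational components of a common slope. So lemma 2.2 gives
$$E_u=(1+\delta)V^2\sum_{m,n}\min(m,n)\,D_{u,m}(T_1)^*\,D_{u,n}(T_2).$$
Dividing the identities of proposition 4.1 by $\delta^{k_1}V$ yields theorem 0.3. ∎

**Lemma 6.1.** *Let $u$ be mixed and $f$ the multiplicity of $\mathbf s_n(c_u)$ in $\Gamma=\operatorname{HFT}(T)$. If $\mu_u$ is the connectivity of $T$, then $f\in V\Lambda$. Otherwise, $f\in\Lambda$.*

*Proof.* The slopes $w$ with $|u\cdot w|=1$ alternate between the two parities other than $\mu_u$. Choose one that is mixed and does not occur in $\Gamma$.

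The curve $\mathbf r(w)$ meets $c_u$ once. By the proof of lemma 2.1, $\langle\mathbf r(w),\mathbf s_n(c_u)\rangle$ is a monomial times $nV^2$. Both curves are fixed by $\mu_u$, so by (1), this monomial is a power of $\delta$.

By proposition 4.1, $\langle\mathbf r(w),\Gamma\rangle$ equals $V^iP_{L(Q_w,T)}$ up to a power of $\delta$. All components of $\Gamma$ contribute with non-negative coefficients. So all exponents of $t$ in $f$ lie in $\mathbb Z+\frac i2$. Here $i=1$ if and only if the connectivity of $T$ differs from $\mu_w$, that is, if and only if it equals $\mu_u$. In this case, $V$ divides $f$ by lemma 1.4. ∎

*Proof of theorem 0.1.* For $f\in\Lambda$, the polynomial $f-\bar f$ lies in $(t-t^{-1})\Lambda$. For each mixed slope $u$, exactly one of $T_1$ and $T_2$ has connectivity $\mu_u$. By lemma 6.1,
$$D_{u,m}(T_1)^*\,D_{u,n}(T_2)\in V(t-t^{-1})^2\Lambda.$$
So theorem 0.3 gives
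$$P_K-P_{K^\mu}\in(1+\delta)V^2(t-t^{-1})^2\Lambda=\Theta\cdot\Lambda.$$
The Conway and Kinoshita–Terasaka knots realise $\Theta$ itself. ∎

*Proof of corollary 0.4.* The genus of $K$ is the largest exponent of $t$ in $P_K$. So part 1 follows from theorem 0.2. Part 2 follows from theorem 0.1, since a non-zero multiple of $\Theta$ has breadth at least 6 in $t$.

For part 3, let $g=g(K)$. The summands $\langle\Gamma^1_w,\Gamma^2_u\rangle$ of $F^1=\delta^{k_1}VP_K$ have non-negative coefficients. So all their exponents of $t$ have absolute value at most $g+\frac12$. By (4), the only summands that can change under mutation are those for which $w=u$ is mixed and both tangles have special components of slope $u$.

Fix such a slope. The following estimates are symmetric in the two tangles, so assume that $T_1$ has connectivity $\mu_u$. Let $f_1$ and $f_2$ be non-zero multiplicities of $\mathbf s_m(c_u)$ in $\Gamma^1$ and of $\mathbf s_n(c_u)$ in $\Gamma^2$. Let $t^\alpha$ occur in $f_1$ and $t^\beta$ in $f_2$. By lemma 2.2 and (3), these terms contribute the exponents $\pm(\beta-\alpha)+\{-1,0,1\}$ to $\langle\Gamma^1_u,\Gamma^2_u\rangle$. They contribute the exponents $\pm(\alpha+\beta)+\{-1,0,1\}$ to $\langle\Gamma^1_u,z\Gamma^2_u\rangle$. In particular,
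$$|\beta-\alpha|\leq g-\tfrac12.$$

The invariant $\Gamma^2$ has a component of some slope $w\neq u$. Otherwise it would consist of special curves of slope $u$, and $\widehat{HFL}(L(Q_u,T_2))$ would vanish. The polynomial $\langle\mathbf r(u),\Gamma^2_w\rangle$ is symmetric by proposition 3.1. So by lemma 2.1, $\langle\mathbf s_m(c_u),\Gamma^2_w\rangle$ is a non-zero symmetric multiple of $V^2$. It therefore has an exponent $\geq1$ and an exponent $\leq-1$. Hence
$$|\alpha|\leq g-\tfrac12.$$

Since $V$ divides $f_1$, the smallest and the largest choice of $\alpha$ differ by at least 1. Thus some choice satisfies $\alpha\leq g-\frac32$, and some choice satisfies $\alpha\geq-(g-\frac32)$. This gives $|\beta|\leq2g-2$. So $|\alpha+\beta|+1\leq3g-\frac32$ for all choices.

As $g\geq1$, all exponents of $t$ in $F^\mu$ are at most $3g-\frac32$. Therefore $g(K^\mu)\leq3g-2$. ∎

**Outlook.** Our arguments use $\mathbb F_2$-coefficients and the hat version of the theory, so they say nothing about $HFK^-$ or $\tau$. For links with several components, we have not determined the absolute $\delta$-grading. Theorem 0.1 does not extend to genus two mutation, by the examples in [MS15]. Finally, we do not know if corollary 0.4(3) is sharp. The generalised Kinoshita–Terasaka and Conway knots have genera $r$ and $2r-1$, see [OS04a], so the best possible linear bound has slope between 2 and 3.
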